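\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathcal C}
\newcommand\B{\mathcal B}
\newcommand\M{\mathcal M}
\newcommand\Z{\mathcal Z}
\newcommand\A{\mathbf A}
\newcommand\un{\mathbf 1}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FPdim}{FPdim}

\numberwithin{equation}{section}

\title{Ocneanu rigidity for Galois objects and module categories without semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an indecomposable exact module category over an arbitrary finite tensor category in characteristic zero is determined, up to finitely many possibilities, by the object of the Drinfeld center underlying its adjoint algebra. In particular a Yetter-Drinfeld module over a finite-dimensional Hopf algebra underlies only finitely many Galois objects, and the Brauer-Picard group of any finite tensor category acts with finite kernel on the center, viewed only as a linear category.
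\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $k$ is an algebraically closed field of characteristic zero and $\C$ is a finite tensor category over $k$. When $\C$ is semisimple, Ocneanu rigidity ensures that it has only finitely many indecomposable exact module categories \cite{eno}, and that its Brauer-Picard group ${\rm BrPic}(\C)$ is finite \cite{eno2}. Both statements fail without semisimplicity. Continuous families of module categories occur already for the Taft algebras \cite{eo}. Bichon \cite{bi} showed that the bi-Galois objects over $u_q(sl(2))^*$, at a root of unity of odd order, form the group ${\rm PSL}(2)$. Other infinite Brauer-Picard groups are computed in \cite{bn,den}, and the failure of rigidity is studied cohomologically in \cite{ghs}. The recent rigidity theorems in \cite{agp,fgsw} keep a separability assumption on the algebra, or a semisimplicity assumption on the acting category.

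The purpose of this paper is to prove a form of Ocneanu rigidity that holds for every finite tensor category and every indecomposable exact module category. Such a module category $\M$ has an adjoint algebra, or full center, $\A_\M$, which is a commutative algebra in the Drinfeld center $\Z(\C)$ \cite{da,sh2}. Shimizu and Yadav \cite{sy} proved that $\M \mapsto \A_\M$ is a bijection onto the isomorphism classes of Lagrangian algebras, so that the \emph{algebra} $\A_\M$ determines $\M$. We show that its multiplication carries no continuous parameter: all the moduli are already visible in the underlying \emph{object}.

\begin{theorem}\label{main}
Let $\C$ be a finite tensor category and let $Z$ be an object of $\Z(\C)$. Up to equivalence, there are only finitely many indecomposable exact $\C$-module categories $\M$ such that $\A_\M \simeq Z$ as objects of $\Z(\C)$.
\end{theorem}

Equivalently, by \cite{sy}, an object of $\Z(\C)$ has only finitely many Lagrangian algebra structures up to isomorphism. If $\C$ is semisimple, finitely many objects have the Frobenius-Perron dimension of an adjoint algebra, and the theorem is exactly the finiteness result of \cite{eno}. For Galois objects it takes the following form.

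\begin{theorem}\label{gal}
Let $H$ be a finite-dimensional Hopf algebra. View each $H$-Galois object as a Yetter-Drinfeld module, through the Miyashita-Ulbrich action. Then only finitely many isomorphism classes of $H$-Galois objects give the same isomorphism class of Yetter-Drinfeld modules.
\end{theorem}

We also get general information on the groups studied in \cite{bi}. For a linear category $\mathcal D$, let $\Aut^{\rm lin}(\mathcal D)$ be the group of isomorphism classes of its linear auto-equivalences. We identify ${\rm BrPic}(\C)$ with the group $\Aut^{\rm br}(\Z(\C))$ of braided auto-equivalences \cite{dn,sy}.

\begin{theorem}\label{brpic}
\begin{enumerate}
\item For any non-degenerate braided finite tensor category $\B$, the forgetful morphism $\Aut^\otimes(\B) \to \Aut^{\rm lin}(\B)$ has finite kernel.
\item For any finite tensor category $\C$, the morphism ${\rm BrPic}(\C) \to \Aut^{\rm lin}(\Z(\C))$ has finite kernel.
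\item The image of $\Aut^\otimes(\C)$ in ${\rm BrPic}(\C)$ has finite index in the stabilizer of the isomorphism class of the object $\A_\C$.
\end{enumerate}
\end{theorem}

It follows that the dual of any factorizable Hopf algebra has finite lazy cohomology (Corollary \ref{lazy}). For $u_q(sl(2))^*$ this group was shown to be trivial in \cite{bi}, as a consequence of the classification of the bi-Galois objects.

The classical proof of Ocneanu rigidity kills first order deformations by averaging, and uses that the global dimension is non-zero. This is not available here, and we work with formal arcs of module categories $\M_t$ instead. The module functors from $\M_0$ to $\M_t$ are the modules over an order $R$ over $k[[t]]$. If the object $\A_{\M_t}$ is constant, then a twisted cocenter of $R$ has no torsion. This forces some module endofunctor of $\M_0$ with non-zero dimension to deform, and averaging over this single object is enough. The second step is a twisted version of an argument on decomposition maps that is known for Hecke algebras from the work of Geck and Rouquier \cite{gr}. No pivotal structure or unimodularity is assumed. The proof gives no bound for the finite numbers above, and it says nothing about deformations of $\C$ itself.

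Section 2 collects the preliminaries, and ends with the result on orders (Proposition \ref{order}). Theorem \ref{main} is proved in Section 3, and the applications are derived in Section 4.

\section{Preliminaries}

\subsection{Notation and conventions}
Our reference for tensor categories is \cite{egno}. For algebras $A$, $B$ in $\C$, we write ${}_A\C$, $\C_B$ and ${}_A\C_B$ for the categories of left modules, right modules and bimodules. In this paper an \emph{exact algebra} is an algebra $B$ such that the left module category $\C_B$ is exact and indecomposable. The space of natural transformations between two linear functors is denoted by $\Nat(-,-)$.

\subsection{Exact algebras and their bimodules}
We shall use the following facts, for which see \cite{eo}, or \cite{egno}, Chapter 7.

$\bullet$ If $\M$ is an indecomposable exact module category and $M \in \M$ is non-zero, then $\M \simeq \C_B$ for the internal endomorphism algebra $B=\underline{\End}(M)$. For $P \in \C$ we have $\underline{\End}(P \otimes M) \simeq P \otimes \underline{\End}(M) \otimes P^*$.

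$\bullet$ Let $A$, $B$ be exact algebras. Every $X \in {}_A\C_B$ has a left dual $X^\vee$ and a right dual ${}^\vee X$ in ${}_B\C_A$. Our convention is that the structure maps of $X^\vee$ are $X^\vee \otimes_A X \to B$ and $A \to X \otimes_B X^\vee$, so that
$$\Hom(Y \otimes_A X, Y') \simeq \Hom(Y, Y' \otimes_B X^\vee), \quad \Hom(X \otimes_B Y, Y') \simeq \Hom(Y, {}^\vee X \otimes_A Y').$$
The relative tensor product of bimodules over exact algebras is exact in each variable, and is projective as soon as one factor is. In ${}_A\C_B$, projective and injective objects coincide.

$\bullet$ For $A$ exact, ${}_A\C_A$ is a finite tensor category of Frobenius-Perron dimension $\FPdim(\C)$. Hence the order of any of its invertible objects is at most $\FPdim(\C)$.

$\bullet$ For $X \in {}_A\C_A$ and $s : X^{\vee\vee} \to X$, the trace ${\rm tr}(X,s) \in k$ is the composite
$$A \longrightarrow X^\vee \otimes_A X^{\vee\vee} \overset{\id \otimes s}\longrightarrow X^\vee \otimes_A X \longrightarrow A.$$
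It is linear in $s$, and additive on short exact sequences compatible with $s$ (\cite{egno}, Section 4.7). If ${\rm tr}(X,s) \neq 0$, then $A$ is a direct summand of the bimodule $X^\vee \otimes_A X$.

\begin{lemma}\label{bounded}
There is a finite set of projective objects of $\C$ such that every indecomposable exact module category is equivalent to $\C_B$, for an algebra $B$ whose underlying object belongs to this set.
\end{lemma}

\begin{proof}
Let $S$ be a simple object of such a module category $\M$, and let $P_i$ be the projective cover of a simple object $L_i$ of $\C$. The multiplicity of $L_i$ in $\underline{\End}(S)$ is $\dim \Hom(P_i \otimes S,S)$, which is at most the multiplicity of $S$ in $P_i \otimes S$. The latter is a diagonal entry of the non-negative matrix by which $P_i$ acts on the Grothendieck group of $\M$. The eigenvalues of this matrix are among those of $P_i$ on the Grothendieck ring of $\C$, so the entry is at most $\FPdim(P_i)$.

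Fix a non-zero projective object $P$. Then $B=\underline{\End}(P \otimes S) \simeq P \otimes \underline{\End}(S) \otimes P^*$ is projective, and its length is bounded independently of $\M$. There are only finitely many projective objects of bounded length.
\end{proof}

For a finite-dimensional algebra $R$, the Nakayama functor on finite-dimensional $R$-modules is $N=R^* \otimes_R -$. It is the right exact functor characterized by natural isomorphisms $\Hom(X,N(P)) \simeq \Hom(P,X)^*$ for $P$ projective, and it is an equivalence if $R$ is self-injective. The next lemma is a form of Radford's formula, see \cite{fss,fgjs}. We include the short proof in order to fix the sides.

\begin{lemma}\label{nakayama}
Put $m=2\cdot \lfloor \FPdim(\C) \rfloor !$, and let $A$ be an exact algebra. There is an invertible $A$-bimodule $V$ such that, for every exact algebra $B$,
$$V \otimes_A N(X) \simeq X^{\vee\vee}$$
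naturally in $X \in {}_A\C_B$. The $m$-th power of this endofunctor of ${}_A\C_B$ is isomorphic to the identity.
\end{lemma}

\begin{proof}
We omit the subscripts on relative tensor products. For bimodules $P$, $X$, $W$ with $P$ projective, we have
$$\Hom(P \otimes X,W)^* \simeq \Hom(P,W \otimes X^\vee)^* \simeq \Hom(W \otimes X^\vee,N(P)) \simeq \Hom(W,N(P) \otimes X^{\vee\vee}).$$
Thus $N(Y \otimes X) \simeq N(Y) \otimes X^{\vee\vee}$ for $Y$ projective, and then for all $Y$ by right exactness. In the same way $N(X \otimes Y) \simeq {}^{\vee\vee}X \otimes N(Y)$. Taking for $Y$ the unit bimodules, we get
$$N(X) \simeq N(A) \otimes X^{\vee\vee} \simeq {}^{\vee\vee}X \otimes N(B).$$
Since $N$ is an equivalence, $N(A)$ and $N(B)$ are invertible. The first assertion holds with $V=N(A)^{-1}$. Moreover $X^{\vee\vee\vee\vee} \simeq V \otimes N(X^{\vee\vee}) \simeq V \otimes X \otimes N(B)$, and the orders of $V$ and $N(B)$ divide $m/2$.
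\end{proof}

\subsection{The adjoint algebra}
Let $\M$ be an indecomposable exact module category. The object $\A_\M=\int_{M \in \M}\underline{\End}(M)$ of $\C$ represents the functor $U \mapsto \Nat(U \otimes -,\id_\M)$, see \cite{sh2}. Let $\pi_M : \A_\M \otimes M \to M$ be the universal natural transformation. By duality, for all $U,W \in \C$ we have a bijection
\begin{equation}\label{univ}
\Hom(U,W \otimes \A_\M) \longrightarrow \Nat(U \otimes -,W \otimes -), \quad f \longmapsto \big((\id_W \otimes \pi_M)(f \otimes \id_M)\big)_M.
\end{equation}
The half-braiding $c_W : \A_\M \otimes W \to W \otimes \A_\M$, which makes $\A_\M$ an object of $\Z(\C)$, is defined by
\begin{equation}\label{half}
\pi_{W \otimes M}=(\id_W \otimes \pi_M)(c_W \otimes \id_M).
\end{equation}
The multiplication of $\A_\M$ plays no role in the proof of Theorem \ref{main}.

If $A$ is an algebra with multiplication $\mu$ and $(Z,c) \in \Z(\C)$, then $A \otimes Z$ is an $A$-bimodule, with left action $\mu \otimes \id$ and right action $(\mu \otimes \id)(\id \otimes c_A)$.

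\begin{lemma}\label{nat}
Let $A$, $B$ be exact algebras, let $\M=\C_B$ and let $W \in {}_A\C_A$. Then
$$\Nat(W \otimes_A -,\id_{{}_A\C_B}) \simeq \Hom_{{}_A\C_A}(W,A \otimes \A_\M).$$
In particular the dimension of the left-hand side depends on $B$ only through the object $\A_\M$ of $\Z(\C)$.
\end{lemma}

\begin{proof}
The objects of ${}_A\C_B$ are the left $A$-modules in $\M$. Each such module $X$ is the coequalizer of the two usual maps $A \otimes A \otimes X \rightrightarrows A \otimes X$, and the two functors in the statement are right exact. By restriction to the free modules $A \otimes M$, a natural transformation between them is therefore the same thing as a family of left $A$-linear maps $\xi_M : W \otimes M \to A \otimes M$, natural in $M \in \M$, such that
$$\xi_M(\rho \otimes \id_M)=(\mu \otimes \id_M)\xi_{A \otimes M},$$
where $\rho$ is the right action on $W$. By \eqref{univ}, a natural family $\xi$ corresponds to a morphism $f : W \to A \otimes \A_\M$, and the maps $\xi_M$ are left $A$-linear if and only if $f$ is. By \eqref{half}, the displayed identity reads $f\rho=(\mu \otimes \id)(\id \otimes c_A)(f \otimes \id_A)$, which says that $f$ is right $A$-linear.
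\end{proof}

\subsection{Orders with torsion-free twisted cocenter}
Let $O=k[[t]]$ and $K=k((t))$. For an $O$-module $X$ we write $X_0=X/tX$ and $X_K=X \otimes_O K$. Let $R$ be an $O$-algebra which is free of finite rank. An $R$-lattice is an $R$-module which is free of finite rank over $O$. Let $\Sigma$ be an invertible $R$-bimodule on which $O$ acts centrally, and let $[R,\Sigma]$ be the $O$-span of the elements $rx-xr$, for $r \in R$ and $x \in \Sigma$.

Consider the pairs $(X,s)$ where $X$ is a finite-dimensional $R_0$-module and $s : \Sigma_0 \otimes_{R_0} X \to X$ is $R_0$-linear. A \emph{trace function} is a $k$-valued function $d$ on isomorphism classes of such pairs which is linear in $s$ and additive on short exact sequences.

\begin{proposition}\label{order}
Assume that
\begin{enumerate}
\item $\Sigma^{\otimes m} \simeq R$ as $R$-bimodules, for some $m \geq 2$;
\item the $O$-module $\Sigma/[R,\Sigma]$ is torsion-free.
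\end{enumerate}
Let $d$ be a trace function such that $d(S,s) \neq 0$ for some pair $(S,s)$ with $S$ simple. Then there exist an $R$-lattice $X$ and a map $s'$ such that $d(X_0,s') \neq 0$.
\end{proposition}

\begin{proof}
The statement is Morita invariant and $R$ is semiperfect, so we may assume that $R$ is basic. Then $\Sigma$ is free of rank one as a left module: $\Sigma=Rg$, with $gr=\sigma(r)g$ for an $O$-algebra automorphism $\sigma$.

We first arrange that $\sigma$ has finite order. By (1), $\sigma^m$ is conjugation by a unit $u$. All the $\sigma^i(u)$ induce this same automorphism, so they differ by central units and commute with each other. Also $\sigma^m(u)=u$. Hence $w=u\sigma(u)\cdots\sigma^{m-1}(u)$ is fixed by $\sigma$, and conjugation by $w$ is $\sigma^n$, where $n=m^2$. The ring $O[w]$ is a finite product of complete local rings with residue field $k$, and $w$ is a unit in it. By Hensel's lemma $w=v^n$ for some $v \in O[w]$. As $\sigma(v)=v$, replacing $g$ by $v^{-1}g$ gives $\sigma^n=\id$.

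Let $R'=\bigoplus_{i \in \mathbb Z/n}Rg^i$ be the skew group algebra, with $g^n=1$. An $R'_0$-module $X$ gives a pair $(X,s)$, with $s(rg \otimes x)=rgx$, and we write $d(X)$ for $d(X,s)$. This is an additive function on $R'_0$-modules. It is not zero: on the simple module $S$ the $n$-th power of $x \mapsto s(g \otimes x)$ is a non-zero scalar, so $S$ becomes an $R'_0$-module after rescaling $s$.

An additive function is a linear combination of Jordan-H\"older multiplicities, and idempotents lift from $R'_0$ to $R'$. So there are idempotents $e_i \in R'$ and scalars $\lambda_i \in k$ such that the element $c=\sum_i \lambda_i e_i$ satisfies
$$d(X)=\sum_i \lambda_i \dim(e_iX)=\Tr(c \,|\, X)$$
for every finite-dimensional $R'_0$-module $X$. Let $c_1$ be the component of $c$ in $Rg$. If the action of $g$ on $X$ is multiplied by an $n$-th root of unity $\zeta$, then $d(X)$ is multiplied by $\zeta$. Averaging over $\zeta$, we obtain
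\begin{equation}\label{c1}
d(X)=\Tr(c_1 \,|\, X).
\end{equation}

Suppose that $d(X_0)=0$ for every $R'$-lattice $X$. We have $\Tr(c \,|\, X_K)=\sum_i \lambda_i \,{\rm rank}(e_iX)=d(X_0)$, and every finite-dimensional $R'_K$-module is of the form $X_K$. Hence $c$ has trace zero on all such modules. Let $f_j$ be representatives of the conjugacy classes of primitive idempotents of $R'_K$, and let $S_j$ be the corresponding simple modules. Conjugate elements differ by a commutator, so $c \equiv \sum_j \lambda'_jf_j$ modulo $[R'_K,R'_K]$, with $\lambda'_j \in k$. Taking the trace on $S_j$ gives $\lambda'_j \dim_K(f_jS_j)=0$, so $\lambda'_j=0$ because the characteristic is zero. Thus $c \in [R'_K,R'_K]$.

It follows that $c_1$ is a sum of commutators $[ag^i,bg^{1-i}]$ with $a,b \in R_K$. Modulo $[R_K,R_Kg]$ we have $g(rg)g^{-1}=gr \equiv rg$ for all $r$, and therefore
$$ag^ibg^{1-i} \equiv g^ibg^{1-i}a=g^i(bg^{1-i}ag^i)g^{-i} \equiv bg^{1-i}ag^i.$$
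So $c_1 \in [R_K,R_Kg]$, and (2) gives $c_1 \in [R,Rg]$. By \eqref{c1}, $d$ vanishes on all $R'_0$-modules, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

We fix $Z \in \Z(\C)$ and a projective object $U$ of $\C$. The pairs $(\mu,\eta) \in \Hom(U \otimes U,U) \times \Hom(\un,U)$ that make $U$ into an associative unital algebra form an affine variety $\mathcal V$. We write $B_y$ for the algebra given by a point $y$. The connected algebraic group $\Gamma=\Aut_\C(U)$ acts on $\mathcal V$, and its orbits are the isomorphism classes of algebras. Let
$$\mathcal S=\{y \in \mathcal V \ : \ B_y \text{ is exact and } \A_{\C_{B_y}} \simeq Z \text{ in } \Z(\C)\}.$$
By Lemma \ref{bounded}, it is enough to show that $\mathcal S$ is a finite union of orbits.

We begin with the averaging step. Let $y_0=(\mu,\eta) \in \mathcal S$ and $A=B_{y_0}$. A tangent vector $(\mu_1,\eta_1)$ to $\mathcal V$ at $y_0$ defines an algebra $B_\epsilon=(U \otimes k[\epsilon],\mu+\epsilon\mu_1,\eta+\epsilon\eta_1)$, where $\epsilon^2=0$. Let $X$ be an $A$-bimodule with right action $\rho$. We say that $X$ \emph{lifts} if there is a left $A$-linear map $\rho_1 : X \otimes U \to X$ such that $\rho+\epsilon\rho_1$ is a right action of $B_\epsilon$ on $X \otimes k[\epsilon]$, that is,
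\begin{gather*}
\rho_1(\rho \otimes \id)+\rho(\rho_1 \otimes \id)=\rho_1(\id \otimes \mu)+\rho(\id \otimes \mu_1), \\
\rho_1(\id \otimes \eta)+\rho(\id \otimes \eta_1)=0.
\end{gather*}

\begin{lemma}\label{average}
Assume that $X$ lifts and that ${\rm tr}(X,s) \neq 0$ for some $s$. Then $(\mu_1,\eta_1)$ is tangent to the orbit $\Gamma y_0$.
\end{lemma}

\begin{proof}
The bimodule $X^\vee \otimes_A X$ lifts, by means of $\id \otimes_A \rho_1$. Direct summands of a bimodule that lifts also lift: if $i$ and $p$ are the inclusion and the projection, then $p\rho_1(i \otimes \id)$ satisfies the two equations. Hence $A$ lifts, say by means of $\rho'_1$. Put
$$f=(\mu+\epsilon\rho'_1)(\eta \otimes \id) : B_\epsilon \longrightarrow A \otimes k[\epsilon].$$
By left $A$-linearity, the deformed right action is $\mu(\id \otimes f)$. The axioms for a right action then say that $f$ is an algebra morphism. Since $f$ is the identity modulo $\epsilon$, the lemma follows.
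\end{proof}

\begin{proposition}\label{open}
Let $Y \subset \mathcal V$ be an irreducible closed $\Gamma$-stable subvariety in which $\mathcal S \cap Y$ is dense. If $y_0 \in \mathcal S \cap Y$ is a smooth point of $Y$, then the orbit $\Gamma y_0$ is open in $Y$.
\end{proposition}

\begin{proof}
Put $A=B_{y_0}$, and let $V$ and $m$ be as in Lemma \ref{nakayama}.

\emph{Step 1: the categories ${}_A\C_{B_y}$ as a family of algebras.}
Let $Q$ be the direct sum of the indecomposable projective objects of ${}_A\C$, each taken once, and let $E=\Hom_{{}_A\C}(Q,Q \otimes U)$. If $y=(\mu,\eta)$ is a point of $\mathcal V$ with values in a commutative $k$-algebra $\Lambda$, then $R_y=E \otimes \Lambda$ is a $\Lambda$-algebra, with product and unit
$$f \cdot f'=(\id_Q \otimes \mu)(f' \otimes \id_U)f, \qquad 1=\id_Q \otimes \eta.$$
When $\Lambda$ is finite-dimensional, $B_y=U \otimes \Lambda$ is an algebra in $\C$, and $Q \otimes B_y$ is a projective generator of ${}_A\C_{B_y}$ with endomorphism algebra $R_y^{\rm op}$. Hence $X \mapsto \Hom_{{}_A\C}(Q,X)$ is an equivalence between ${}_A\C_{B_y}$ and the category of finite-dimensional left $R_y$-modules.

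Since $V \otimes_A -$ is an auto-equivalence of ${}_A\C$, there is an isomorphism $\iota : V \otimes_A Q \to Q$. The formula $\gamma(f)=(\iota \otimes \id_U)(\id_V \otimes_A f)\iota^{-1}$ defines a linear automorphism of $E$, which is an algebra automorphism of every $R_y$. Under the above equivalence, $V \otimes_A -$ corresponds to twisting the action by $\gamma^{-1}$. Let $\Sigma_y$ be the $R_y$-bimodule $\Hom_\Lambda(R_y,\Lambda)$, with its left action twisted by $\gamma^{-1}$. The formation of $R_y$ and $\Sigma_y$ commutes with base change.

For $y \in \mathcal S$, the functor $\Sigma_y \otimes_{R_y} -$ corresponds to $V \otimes_A N(-)$. By Lemma \ref{nakayama} this is the double dual functor, and $\Sigma_y^{\otimes m} \simeq R_y$.

\emph{Step 2: two maps of constant rank.}
Let $\Lambda$ be the coordinate ring of an affine open neighborhood of $y_0$ in $Y$, and let $R_\Lambda$, $\Sigma_\Lambda$ correspond to the tautological $\Lambda$-point. The algebra $R_{y_0}$ is self-injective, so $R_{y_0}^*$ is a projective generator. For a finitely generated $R_\Lambda$-module that is flat over $\Lambda$, the property of being a projective generator extends from a fiber to a neighborhood. Also the endomorphisms of the left module $\Hom_\Lambda(R_\Lambda,\Lambda)$ are exactly the right multiplications. After shrinking the neighborhood, $\Sigma_\Lambda$ is therefore an invertible bimodule. In particular $\Sigma_\Lambda^{\otimes m}$ is projective over $\Lambda$.

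Let $b_1,\ldots,b_r$ be a basis of $E$. Consider the following maps between finitely generated projective $\Lambda$-modules:
\begin{align*}
\delta : \Sigma_\Lambda^{\oplus r} &\longrightarrow \Sigma_\Lambda, & (x_i)_i &\longmapsto \sum_i (b_ix_i-x_ib_i), \\
\delta' : \Sigma_\Lambda^{\otimes m} &\longrightarrow (\Sigma_\Lambda^{\otimes m})^{\oplus r}, & x &\longmapsto (b_ix-xb_i)_i.
\end{align*}
Let $y \in \mathcal S$ be a point of our neighborhood. The dual of ${\rm Coker}(\delta_y)=\Sigma_y/[R_y,\Sigma_y]$ is the space of bimodule maps $\Sigma_y \to R_y^*$, that is, $\Nat(V \otimes_A N(-),N)$. Since $N$ is an equivalence, Lemma \ref{nat} gives
$$\dim {\rm Coker}(\delta_y)=\dim \Nat(V \otimes_A -,\id)=\dim \Hom_{{}_A\C_A}(V,A \otimes Z).$$
Since $\Sigma_y^{\otimes m} \simeq R_y$, the kernel of $\delta'_y$ is isomorphic to the center of $R_y$, and the same lemma gives
$$\dim {\rm Ker}(\delta'_y)=\dim \Nat(\id,\id)=\dim \Hom_{{}_A\C_A}(A,A \otimes Z).$$
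Thus each of $\delta$, $\delta'$ has the same rank at all the points of a dense subset containing $y_0$. This rank must be the generic one. After shrinking again, both maps have constant rank. As $\Lambda$ is reduced, their cokernels are projective, and their kernels commute with arbitrary base change.

\emph{Step 3: restriction to an arc.}
Let $(\mu_1,\eta_1)$ be a tangent vector to $Y$ at $y_0$. Since $y_0$ is smooth, it extends to a morphism $\Lambda \to O=k[[t]]$. Let $R$ and $\Sigma$ be obtained by this base change, so that $R_0=R_{y_0}$. By Step 2, $\Sigma/[R,\Sigma]$ is a free $O$-module. The image of $1$ under a bimodule isomorphism $R_0 \to \Sigma_0^{\otimes m}$ belongs to ${\rm Ker}(\delta'_{y_0})$. Again by Step 2, it lifts to an element $x \in \Sigma^{\otimes m}$ commuting with $R$. The bimodule map $R \to \Sigma^{\otimes m}$, $a \mapsto ax$, is bijective modulo $t$, hence bijective. So both assumptions of Proposition \ref{order} hold.

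The category of finite-dimensional $R_0$-modules is ${}_A\C_A$, and we fix an isomorphism between $\Sigma_0 \otimes_{R_0} -$ and the double dual functor. Then $d={\rm tr}$ is a trace function, and it does not vanish on the simple object $A$. Proposition \ref{order} provides an $R$-lattice $X$ such that ${\rm tr}(X_0,s) \neq 0$ for some $s$.

By Step 1, applied to $O/t^2O=k[\epsilon]$, the module $X/t^2X$ corresponds to an $A$-$B_\epsilon$-bimodule $\widetilde X$ for which $\epsilon$ induces an isomorphism $X_0=\widetilde X/\epsilon\widetilde X \to \epsilon\widetilde X$. As a left $A$-module, $X_0$ is a direct summand of $X_0 \otimes U$, through the unit and the right action. Since $U$ is projective, $X_0$ is projective in ${}_A\C$. A left $A$-linear section of $\widetilde X \to X_0$ identifies $\widetilde X$ with $X_0 \otimes k[\epsilon]$, which shows that $X_0$ lifts.

By Lemma \ref{average}, $(\mu_1,\eta_1)$ is tangent to $\Gamma y_0$. This holds for every tangent vector to $Y$ at $y_0$, so $\dim \Gamma y_0=\dim Y$. An orbit is open in its closure, and the proposition follows.
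\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that every $\Gamma$-stable subset $\mathcal T \subset \mathcal S$ is a finite union of orbits, by induction on the dimension of its closure. There is nothing to prove if $\mathcal T$ is empty. Otherwise, each irreducible component $Y$ of $\overline{\mathcal T}$ is $\Gamma$-stable, because $\Gamma$ is connected. The set $\mathcal T \cap Y$ is dense in $Y$, so it contains a smooth point of $Y$. By Proposition \ref{open}, the orbit of this point is open and dense in $Y$. Removing one such orbit for each component, we obtain a $\Gamma$-stable subset of $\mathcal T$ whose closure has smaller dimension, and the induction hypothesis applies.
\end{proof}

\section{Application to Galois objects and Brauer-Picard groups}

Let $H$ be a finite-dimensional Hopf algebra and let $T$ be a right $H$-Galois object. We write $h^{[1]} \otimes h^{[2]}$ for the preimage of $1 \otimes h$ under the canonical map $T \otimes T \to T \otimes H$. The Miyashita-Ulbrich action $x \cdot h=h^{[1]}xh^{[2]}$ makes $T$ into a Yetter-Drinfeld module. In other words it is an object of the center of the category of finite-dimensional right $H$-comodules, with half-braiding $x \otimes w \mapsto w_{(0)} \otimes x \cdot w_{(1)}$.

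\begin{proof}[Proof of Theorem \ref{gal}]
Let $\C$ be this category of comodules and let $\M=\C_T$. For every $M \in \M$ the multiplication map $M^{{\rm co}H} \otimes T \to M$ is bijective \cite{schn}. So $\M$ is semisimple, with $T$ as its only simple object, and hence is exact and indecomposable. It determines the comodule algebra $T=\underline{\End}(T)$ up to isomorphism.

We have $\A_\M=T$ as a comodule, and $\pi_T$ is the multiplication. By naturality, $\pi_M(x \otimes vz)=vxz$ for $v \in M^{{\rm co}H}$ and $x,z \in T$. For $W \in \C$ and $w \in W$, the element $(w_{(0)} \otimes w_{(1)}^{[1]}) \otimes w_{(1)}^{[2]}$ lies in $(W \otimes T)^{{\rm co}H} \otimes T$, and is sent to $w \otimes 1$ by the multiplication map. Therefore
$$\pi_{W \otimes T}(x \otimes w \otimes z)=w_{(0)} \otimes (x \cdot w_{(1)})z.$$
By \eqref{half}, $\A_\M$ is the Yetter-Drinfeld module $T$, and Theorem \ref{main} concludes the proof.
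\end{proof}

\begin{remark}
{\rm The isomorphism class of the Yetter-Drinfeld module cannot be replaced by its list of composition factors. There are only finitely many such lists in a given dimension, whereas the Galois objects over $u_q(sl(2))^*$ are parametrized by ${\rm SL}(2)/k^*$ \cite{bi}.}
\end{remark}

For $F \in \Aut^\otimes(\C)$, we denote by $\widetilde F$ the induced braided auto-equivalence of $\Z(\C)$.

\begin{lemma}\label{kernel}
For any finite tensor category $\C$, the morphism $\Aut^\otimes(\C) \to \Aut^{\rm lin}(\Z(\C))$, $F \mapsto \widetilde F$, has finite kernel.
\end{lemma}

\begin{proof}
Let $\mathcal E=\C \boxtimes \C^{\rm op}$, where $\C^{\rm op}$ has the reversed tensor product. Then $\C$ is an indecomposable exact $\mathcal E$-module category. Let $Z \in \Z(\mathcal E) \simeq \Z(\C) \boxtimes \Z(\C^{\rm op})$ be its adjoint algebra, and let ${}^F\C$ be the pullback of this module category along $F \boxtimes \id$. By transport of structure, the adjoint algebra of ${}^F\C$ is $(\widetilde F^{-1} \boxtimes \id)(Z)$. This object is isomorphic to $Z$ when $F$ is in the kernel. By Theorem \ref{main}, the corresponding bimodule categories ${}^F\C$ fall into finitely many equivalence classes.

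An equivalence of bimodule categories ${}^F\C \to {}^G\C$ is, as a right module functor, of the form $g \otimes -$ for an invertible object $g$. Its left module structure is then an isomorphism of tensor functors $G \simeq g \otimes F(-) \otimes g^*$. Since $\C$ has finitely many invertible objects, each class comes from finitely many $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{brpic}]
(1) Since $\B$ is non-degenerate, we have $\Z(\B) \simeq \B \boxtimes \B^{\rm rev}$ \cite{sh1}. The first factor consists of the objects $(X,c_{X,-})$, where $c$ is the braiding. Because ${\rm Ext}^1(\un,\un)=0$ (\cite{egno}, Theorem 4.4.1), an object lies in this factor if and only if all its composition factors do.

Let $\mathcal K$ be the kernel in the statement. The elements $F \in \mathcal K$ such that $\widetilde F$ fixes the isomorphism class of every simple object of $\Z(\B)$ form a subgroup $\mathcal K_0$ of finite index. For $F \in \mathcal K_0$, the functor $\widetilde F$ preserves the first factor. This means that $F$ transports $c_{X,-}$ to $c_{F(X),-}$, so $F$ is braided. Hence $\widetilde F \simeq F \boxtimes F$, which is isomorphic to the identity as a linear functor. By Lemma \ref{kernel}, $\mathcal K_0$ is finite, and so is $\mathcal K$.

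(2) Apply (1) to the non-degenerate category $\B=\Z(\C)$.

(3) The image of $\Aut^\otimes(\C)$ is the stabilizer of the isomorphism class of the algebra $\A_\C$, and every Lagrangian algebra is the adjoint algebra of an indecomposable exact module category (\cite{sy}, Theorems A and C). By Theorem \ref{main}, the orbit of this isomorphism class under the stabilizer of the object $\A_\C$ is finite.
\end{proof}

We end with the lazy cohomology of \cite{bc}. For a finite-dimensional Hopf algebra $H$, the group ${\rm H}^2_\ell(H^*)$ is the kernel of $\Aut^\otimes({\rm mod}(H)) \to \Aut^{\rm lin}({\rm mod}(H))$.

\begin{corollary}\label{lazy}
If $H$ is a finite-dimensional factorizable Hopf algebra, for instance a Drinfeld double, then ${\rm H}^2_\ell(H^*)$ is finite. Moreover the second Davydov-Yetter cohomology group of the identity functor of any non-degenerate braided finite tensor category $\B$ vanishes.
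\end{corollary}

\begin{proof}
The first assertion is a particular case of Theorem \ref{brpic}(1). The tensor structures on $\id_\B$ form a closed subgroup of the group of units of $\End(\otimes)$. This subgroup is smooth, since the characteristic is zero, and its Lie algebra is the space of Davydov-Yetter $2$-cocycles. By Theorem \ref{brpic}(1), the image of $\Aut(\id_\B)$ has finite index in it. The two groups thus have the same Lie algebra, so every $2$-cocycle is a coboundary.
\end{proof}

\begin{remark}
{\rm Non-degeneracy cannot be omitted in Theorem \ref{brpic}(1), and $\Z(\C)$ cannot be replaced by $\C$ in Lemma \ref{kernel}. Indeed the Sweedler algebra is triangular and self-dual, and its lazy cohomology group is $(k,+)$ \cite{bc}.}
\end{remark}

\end{document}
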